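\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bC{\mathbb C}
\newcommand\bE{\mathbb E}
\newcommand\bR{\mathbb R}
\newcommand\bT{\mathbb T}
\newcommand\bZ{\mathbb Z}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cQ{\mathcal Q}
\newcommand\cT{\mathcal T}
\newcommand\cV{\mathcal V}
\newcommand\cX{\mathcal X}
\newcommand\sA{\mathsf A}
\newcommand\sB{\mathsf B}
\newcommand\sE{\mathsf E}
\newcommand\sG{\mathsf G}
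\newcommand\sN{\mathsf N}
\newcommand\sP{\mathsf P}
\newcommand\sfa{\mathsf a}
\newcommand\sfc{\mathsf c}
\newcommand\sfd{\mathsf d}
\newcommand\fB{\mathfrak B}
\newcommand\fe{\mathfrak e}
\newcommand\fg{\mathfrak g}
\newcommand\fj{\mathfrak j}
\newcommand\bj{\mathbf j}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\ip[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Heat equation from a single chaotic degree of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain the heat equation, as a diffusive limit in probability, for a harmonic chain of charged particles in a spatially uniform magnetic-like field driven by one orbit of an expanding circle map. The time scale of the field is small but independent of the size of the chain. For initial data with bounded second moment matrix, the result holds if and only if the ergodic arrangement of the charges is aperiodic. For a pinned chain with independent random charges, it holds for all initial configurations with a macroscopic energy profile.
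\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Diffusion of energy is commonly attributed to microscopic chaos. It is natural to ask how much chaos is really needed. Rigorous derivations of the heat equation for chains of oscillators use a great deal of it: each particle, or each bond, is given a source of randomness of its own.

For harmonic chains this source is usually an energy conserving noise; see \cite{BO,Be,KLO}. Most such results concern the expected energy profile. A law of large numbers for the pinned chain with velocity flips, under a fourth moment condition on the initial data, was obtained recently by Komorowski, Olla and Simon \cite{KOS}.

Canestrari, Liverani and Olla \cite{CLO} showed that the noise can be replaced by a deterministic force. In their chain the velocity of each of the $N$ particles is rotated by a magnetic-like field, which is updated at intervals of length $\ve$ by an expanding map of the circle. They proved that the expected energy profile converges to a solution of the heat equation when $\ve\le N^{-\alpha}$, $\alpha>6$. They left open the case of small fixed $\ve$, and convergence in probability. Their initial conditions make the fields at different sites (conditionally) independent, so the forcing still consists of $N$ separate chaotic systems.

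In this paper we show that one chaotic system is enough. We allow the particles to share their driving systems according to any stationary ergodic pattern. One extreme is the model of \cite{CLO}. The other is a chain of particles with different charges in a field that does not depend on the position. For every aperiodic pattern we derive the heat equation at small fixed $\ve$. When there are finitely many driving systems the convergence holds in probability, and aperiodicity is then necessary as well as sufficient. For sufficiently random patterns the initial positions and velocities can be arbitrary. In the one-field model the whole randomness of the evolution may thus consist of a single point of the circle.

Closely related results exist for the lattice Schr\"odinger equation. Starting from a formula of Pillet \cite{Pi}, Kang and Schenker \cite{KS} proved diffusion in the mean for Markovian potentials that distinguish any two sites in a uniform way; see also \cite{Sc}. For spatially periodic potentials, Hamza, Kang and Schenker \cite{HKS} found instead a superposition of heat equations, caused by the conservation of quasi-momentum. Noisy chains with uniform or alternating charges in a static field are studied in \cite{SS}.

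Sharing the field creates two difficulties. First, distant stretches of the chain with the same pattern feel exactly the same force, so correlations between them do not decay at a uniform rate. Second, a common forcing does not average out in space by independence.

To deal with the first, we enlarge the space of covariances by the state of the field, as in \cite{Pi,KS}, and use tensor products of transfer operators, as in the theory of coupled map lattices \cite{BK}. We then eliminate the field. The resulting evolution is in divergence form with respect to a gradient made of commutators. After a hypocoercive change of norm, in the manner of \cite{DMS}, it can be treated by stochastic homogenization \cite{PV,Al,ZP}, which needs no gap. To deal with the second, we prove that the limiting fourth moments are invariant under the Lie algebra generated by the harmonic force and the field. For aperiodic patterns this algebra is so large that no fluctuation can survive. This step is inspired by the fact that certain infinite dimensional groups have no nontrivial pointwise measure preserving actions \cite{GTW}. Arbitrary initial data are handled by Nash's method \cite{Na}.

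\section{The deterministic model and the results}

Let $f\in\cC^\infty(\bT,\bT)$ with $\inf f'>1$, and let $\mu(d\theta)=\rho_\star(\theta)d\theta$ be its absolutely continuous invariant probability measure. The density $\rho_\star$ is smooth and positive. For smooth real $g$ with $\mu(g)=0$ put
\[
\gamma(g)=\frac12\mu(g^2)+\sum_{n\ge1}\mu(g\cdot g\circ f^n).
\]
We fix a finite set $\fB$ of smooth real functions with zero $\mu$-average, and assume throughout that
\begin{equation}\label{eq:B}
\gamma(g)>0\ \text{ for }g\in\operatorname{span}\fB\setminus\{0\},\qquad b+b'\ne0\ \text{ for }b,b'\in\fB .
\end{equation}
If $\fB$ consists of positive multiples of one function $b$, this is just the condition $\gamma(b)>0$ of \cite{CLO}.

Each site $x\in\bZ$ has a \emph{type} $\sigma_x=(\alpha_x,b_x)\in[0,1]\times\fB$. The \emph{label} $\alpha_x$ says which chaotic system drives the site, and $b_x$ says how. The \emph{pattern} $\sigma=(\sigma_x)$ is drawn once and for all from a stationary ergodic law $\mathbf P$.

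\begin{definition}
The pattern is \emph{aperiodic} if $\mathbf P(\sigma_0\ne\sigma_d)>0$ for every $d\ge1$, and \emph{periodic} otherwise. It is \emph{irregular} if, for some $c_0>0$, the conditional law of $\sigma_0$ given $(\sigma_x)_{x\ne0}$ has almost surely no atom of mass larger than $1-c_0$.
\end{definition}

Irregular patterns are aperiodic. Every non-constant i.i.d.\ sequence is irregular. The Fibonacci and Thue--Morse systems give aperiodic patterns which are not irregular.

We identify $\bZ_N$ with $\{1,\dots,N\}$ and attach an angle $\theta_\alpha\in\bT$ to each label that occurs. For $\omega_0\ge0$ and $\ve\in(0,1)$, the positions and velocities $q_x,p_x\in\bR^2$, $x\in\bZ_N$, obey
\begin{equation}\label{eq:det}
\dot q_x=p_x,\qquad
\dot p_x=(\Delta-\omega_0^2)q_x+\ve^{-\frac12}b_x\bigl(f^{\lfloor t/\ve\rfloor}(\theta_{\alpha_x})\bigr)Jp_x .
\end{equation}
Here $\Delta$ is the discrete Laplacian and $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The main examples are the following.
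\begin{enumerate}
\item[(E1)] $\fB=\{b\}$ and the $\alpha_x$ are independent and uniform in $[0,1]$. Every site has its own angle. This is the model of \cite{CLO}.
\item[(E2)] $\fB=\{b\}$ and $\alpha_x\in\{0,1\}$. These are still the equations of \cite{CLO}, but the $N$ angles start on an invariant two-dimensional torus of $\bT^N$.
\item[(E3)] $\alpha_x=0$ and $b_x=c_xb$, where the charges $c_x$ take finitely many positive values. There is one angle, and the field is uniform in space.
\end{enumerate}

The energy of the particle $x$ is $\fe_x=\frac12(|p_x|^2+|q_x-q_{x-1}|^2+\omega_0^2|q_x|^2)$. The total energy is conserved, and we work on the shell $\Sigma_N=\{\sum_x\fe_x=N\}$. The empirical energy profile is the random probability measure $\xi_N(t)$ on $\bT$ given by
\[
\xi_N(t,\vf)=\frac1N\sum_{x\in\bZ_N}\vf\Bigl(\frac xN\Bigr)\fe_x(N^2t).
\]
Let $\kappa\ge1$ solve $\kappa-\kappa^{-1}=\omega_0$, and set
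\[
r_x=(\partial q)_x=\kappa q_x-\kappa^{-1}q_{x-1},\qquad w=(r,p).
\]

\begin{definition}
A sequence of initial laws is \emph{admissible} if $(q,p)\in\Sigma_N$, the angles $\theta_\alpha$ are independent of each other and of $(q,p)$, and they have $\cC^1$ densities with $|\rho_\alpha'|\le C_0\rho_\alpha$, where $C_0$ does not depend on $N,\alpha$. It is \emph{thermal} if, moreover, $\bE[(v\cdot w)^2]\le C|v|^2$ for all $v\in\bR^{4N}$, with $C$ independent of $N$.
\end{definition}

The symbol $\bE$ always refers to the initial law, at fixed pattern. Local Gibbs states with temperature bounded above and below, rescaled to $\Sigma_N$, are thermal. A deterministic choice of $(q,p)$ is admissible but not thermal.

Given $D>0$ and a probability measure $\cE_0$ on $\bT$, let $\cE(t)$ solve
\begin{equation}\label{eq:heat}
\partial_t\cE=D\,\partial_u^2\cE,\qquad \cE(0)=\cE_0,
\end{equation}
and write $\cE(t,\vf)=\int\vf\,d\cE(t)$.

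\begin{theorem}[Main Theorem]\label{thm:main}
There is $\ve_0>0$, depending only on $f,\fB,\omega_0$, and in \textup{(ii)} also on the number of types, with the following property. To each aperiodic $\mathbf P$ corresponds a continuous function $D:[0,\ve_0]\to(0,\infty)$ such that, for every $\ve_*\in[0,\ve_0]$ and $\mathbf P$-almost every pattern, the statements below hold with $D=D(\ve_*)$ in \eqref{eq:heat}.

Let $\ve=\ve_N\in(0,\ve_0]$ converge to $\ve_*$, and let the initial laws be admissible. Assume one of the following:
\begin{enumerate}
\item[(T)] the initial laws are thermal;
\item[(I)] the pattern is irregular and $\omega_0>0$.
\end{enumerate}
Then, for all $\vf\in\cC^0(\bT)$:
\begin{enumerate}
\item[(i)] If $\bE\,\xi_N(0)\to\cE_0$ weakly, then
\[
\lim_{N\to\infty}\sup_{t\ge0}\bigl|\bE\,\xi_N(t,\vf)-\cE(t,\vf)\bigr|=0 .
\]
\item[(ii)] If there are finitely many types and $\xi_N(0)\to\cE_0$ weakly in probability, then
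\[
\lim_{N\to\infty}\sup_{t\ge0}\bE\bigl|\xi_N(t,\vf)-\cE(t,\vf)\bigr|^2=0 .
\]
\end{enumerate}
Finally, if $\gamma(b)=\gamma$ for all $b\in\fB$, then for every aperiodic pattern
\begin{equation}\label{eq:D0}
D(0)=\frac1{2\gamma\kappa^2}=\frac1{\gamma\bigl(2+\omega_0^2+\omega_0\sqrt{\omega_0^2+4}\,\bigr)} .
\end{equation}
\end{theorem}

The proof is completed in Section \ref{sec:final}. The next result, proved in Appendix \ref{app:sharp}, shows that aperiodicity is the exact condition for (ii), and that the alternative (T) or (I) cannot simply be dropped.

\begin{theorem}\label{thm:sharp}
\textup{(a)} For every periodic pattern, every sequence $\ve_N$ and every $D>0$, conclusion \textup{(ii)} fails for some thermal initial laws satisfying its hypothesis.

\textup{(b)} Let $\omega_0>0$ and $\ve_N\le\ve_0$. There is an aperiodic $\mathbf P$ with two types for which, almost surely, the following happens for suitable deterministic $(q,p)$. Along a subsequence, $\bE\,\xi_N(t)$ converges for all $t\ge0$ to one and the same Dirac mass.
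\end{theorem}

\subsection{Comments on the results}
In example (E3), with i.i.d.\ charges and $\omega_0>0$, take any deterministic configurations with a limiting energy profile. By Theorem \ref{thm:main}, at any given time the profile is close to the solution of \eqref{eq:heat} for all $\theta\in\bT$ outside a set of vanishing Lebesgue measure.

In example (E1), part (i) and \eqref{eq:D0} give the limit of \cite{CLO}, with the same coefficient, for every sequence $\ve_N\to0$. Part (i) also covers fixed $\ve$.

Three limitations should be noted. Unlike \cite{CLO}, we give no rate of convergence. We take product laws for the angles, and do not consider the more general standard families of \cite{CLO}. Finally, we prove (ii) only for finitely many types, so in (E1) our result concerns the mean.

From now on $C,c$ denote positive constants independent of $N$ and $\ve$, and $N$ is large.

\section{Dynamics: basic facts}

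\subsection{Quadratic observables}
Identify $\bR^2$ with $\bC$ so that $J$ is multiplication by $i$, and write $\dagger$ for the conjugate transpose. Since $\partial^\dagger\partial=\omega_0^2-\Delta$, Equation \eqref{eq:det} becomes
\[
\dot w=\bigl(A+\ve^{-\frac12}B(f^{\lfloor t/\ve\rfloor}\theta)\bigr)w,\quad
A=\begin{pmatrix}0&\partial\\-\partial^\dagger&0\end{pmatrix},\quad
B(\theta)=\begin{pmatrix}0&0\\0&i\diag b_x(\theta_{\alpha_x})\end{pmatrix},
\]
where $f$ acts on each angle. Both matrices are skew-adjoint. Hence $w_n:=w(n\ve)=U_n(\theta)w_0$ with $U_n$ unitary. The macroscopic time of step $n$ is $t_n=n\ve/N^2$. A direct computation gives
\begin{equation}\label{eq:density}
|r_x|^2+|p_x|^2=2\fe_x+(1-\kappa^{-2})(|q_x|^2-|q_{x-1}|^2),
\end{equation}
so $|w|^2=2N$ on $\Sigma_N$.

Let $\cH$ be the space of complex $2N\times2N$ matrices. We view its elements either as kernels $Q(x,y)$ with values in the $2\times2$ matrices, or as made of four blocks $Q^{rr},Q^{rp},Q^{pr},Q^{pp}$. Set
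\[
\ip QR=\frac1{2N}\Tr Q^\dagger R,\qquad \|Q\|^2=\ip QQ,\qquad \|Q\|_1=\frac1{2N}\Tr|Q| ,
\]
and let $\|Q\|_\infty$ be the operator norm, which is dual to $\|\cdot\|_1$. We have
\[
\|Q\|_1\le\|Q\|\le\sqrt{2N}\,\|Q\|_1,\qquad \|Q\|\le\|Q\|_\infty\le\sqrt{2N}\,\|Q\| .
\]
Adjoints of operators acting on $\cH$ are denoted by $*$. Define
\[
Z_n(Q)=\ip Q{w_nw_n^\dagger}=\frac{(Qw_n)^\dagger w_n}{2N},\qquad
R_n^{(\iota)}=\bE\bigl[(w_nw_n^\dagger)^{\otimes\iota}\bigr]\in\cH^{\otimes\iota},\quad\iota=1,2,
\]
and $R_n=R_n^{(1)}$. Then $\|R_n\|_1=1$ and $\overline{Z_n(Q)}=Z_n(Q^\dagger)$. By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
\bE|Z_n(Q)|^2\le\frac1{2N}\bE|Qw_n|^2\le\|R_n\|_\infty\|Q\|^2 .
\end{equation}
If $\tilde w_n$ is an independent copy of $w_n$, then $0\le\ip{w_nw_n^\dagger}{\tilde w_n\tilde w_n^\dagger}\le2N$. Comparing the first two moments of this variable gives
\begin{equation}\label{eq:R2}
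\|R_n^{(2)}\|^2\le2N\|R_n\|^2 .
\end{equation}
For thermal data $\sup_n\|R_n\|_\infty\le C$, because $R_n=\bE[U_nR_0U_n^\dagger]$.

A function $\vf$ on $\bT$ is identified with the matrix of multiplication by $\vf(x/N)$. This matrix commutes with $B$. For smooth $\vf$,
\begin{equation}\label{eq:current}
\bigl\|N[A,\vf]-\vf'\fj\bigr\|_\infty\le C/N,\qquad \fj(x,y)=(y-x)A(x,y),
\end{equation}
where $y-x\in\{0,\pm1\}$. Thus $w^\dagger\vf w/2N$ moves with speed $\cO(1/N)$. Together with \eqref{eq:density} this gives
\begin{equation}\label{eq:speed}
|Z_n(\vf)-Z_0(\vf)|\le\frac{Cn}N,\qquad
|\xi_N(t,\bar\vf)-Z_n(\vf)|\le\frac CN\quad\text{for }t\in[t_n,t_{n+1}] .
\end{equation}

\subsection{A gradient made of commutators}
Let $\sA=[A,\cdot\,]$ and $\sB=[B(\theta),\cdot\,]$, extended to $\cH\otimes\cH$ by the Leibniz rule. Note that $\sA^*=-\sA$.

The operator $\sB$ multiplies each entry of an element of $\cH^{\otimes\iota}$ by a function $ig(\theta)$. Here $g$ is a sum of terms $\pm b_x(\theta_{\alpha_x})$, one for each $p$-index of the entry. Write $g=\sum_\alpha g_\alpha(\theta_\alpha)$. Let $\Pi$ be the orthogonal projection on the entries with $g\not\equiv0$, and let $\Gamma$ multiply each entry by $\sum_\alpha\gamma(g_\alpha)$. Then
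\begin{equation}\label{eq:Pi}
\sB=\Pi\sB=\sB\Pi,\qquad c\,\Pi\le\Gamma\le C\,\Pi,\qquad(1-\Pi)\sA(1-\Pi)=0 .
\end{equation}
The second relation follows from \eqref{eq:B}, since there are finitely many possible $g_\alpha$. The third holds because $\sA$ changes one $r$-index into a $p$-index or conversely, and so changes $g$ by some $\pm b_x\ne0$. We define
\[
\nabla R=(\sA R,\Pi R),\qquad\text{so that}\qquad\nabla^*(G_1,G_2)=-\sA G_1+\Pi G_2 .
\]

For $\iota=1$, the projection $\Pi$ keeps the blocks $rp$ and $pr$, and the entries $R^{pp}(x,y)$ with $\sigma_x\ne\sigma_y$. Putting $\delta R(x,y)=R^{pp}(x+1,y+1)-R^{pp}(x,y)$, we have the identities
\begin{equation}\label{eq:wave}
\begin{gathered}
(\sA R)^{rp}=\partial R^{pp}-R^{rr}\partial,\qquad
[\Delta,R^{pp}]=(\sA R)^{pr}\partial-\partial^\dagger(\sA R)^{rp},\\
\delta R(x+1,y-1)-\delta R(x,y)=[\Delta,R^{pp}](x+1,y).
\end{gathered}
\end{equation}

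\section{Time evolution of second and fourth moments}

\subsection{The effective generator and the main estimate}
In this section the pattern is arbitrary. We show that, after a short transient, the moments obey an autonomous equation. Let $n_0=\lceil\sqrt N\,\rceil$.

\begin{theorem}\label{thm:reduction}
There are $\ve_0,\beta>0$, depending only on $f,\fB,\omega_0$, such that for $\ve\le\ve_0$ and $\iota=1,2$ there is an operator $T=1+\ve L$ on $\cH^{\otimes\iota}$ with the following properties.
\begin{enumerate}
\item[(a)] $L=\sA+\nabla^*\sfc\nabla$, where $\|\sfc-\diag(0,-\Gamma)\|\le C\sqrt\ve$.
\item[(b)] The self-adjoint operators $M_\pm=1\pm\beta(\sA\Pi-\Pi\sA)$ satisfy $\frac12\le M_\pm\le2$, and
\[
\Re\ip R{M_+LR}\le-c\|\nabla R\|^2,\quad
\ip{TR}{M_+TR}\le\ip R{M_+R}-c\ve\|\nabla R\|^2 .
\]
The same holds with $M_-,L^*,T^*$ in place of $M_+,L,T$.
\item[(c)] For admissible initial laws and $n'\ge n\ge n_0$,
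\[
\|R^{(\iota)}_{n'}-T^{n'-n}R^{(\iota)}_n\|\le Ce^{-c\sqrt N},
\]
uniformly in the law of $(q,p)$.
\end{enumerate}
\end{theorem}

We write $T_2,L_2$ when $\iota=2$ has to be stressed. Before the proof we record some consequences. By (b),
\begin{equation}\label{eq:energy}
\|T^n\|\le2,\qquad\ve\sum_{n\ge0}\|\nabla T^nR\|^2\le C\|R\|^2 .
\end{equation}
By \eqref{eq:Pi}, $\sA=\sA\Pi+\Pi\sA-\Pi\sA\Pi$. Moreover $M_-=1+\beta\nabla^*\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\nabla$. Therefore
\begin{equation}\label{eq:div}
\begin{aligned}
-L^*&=\nabla^*\sfd\nabla,&\qquad\sfd&=\begin{pmatrix}0&-1\\1&-\sA\end{pmatrix}-\sfc^*,\\
-M_-L^*&=\nabla^*\sfa\nabla,&\sfa&=\Bigl(1+\beta\begin{pmatrix}0&1\\1&0\end{pmatrix}\nabla\nabla^*\Bigr)\sfd .
\end{aligned}
\end{equation}
In particular,
\begin{equation}\label{eq:sector}
|\ip Q{LR}|\le C\|\nabla Q\|\,\|\nabla R\|,\qquad\Re\ip{\nabla R}{\sfa\nabla R}\ge c\|\nabla R\|^2 .
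\end{equation}

\subsection{Proof of Theorem \ref{thm:reduction}}

\subsubsection{The transfer operator}
Define $\cL$ by $\mu(g'\,\cL g)=\mu(g\cdot g'\circ f)$ for all $g,g'$, so that $\cL1=1$. We use the classical spectral gap on the Sobolev space $H=H^1(\bT)$, see \cite[Chapter 2]{Ba}: there is $\nu_1<1$ such that $\|\cL^ng\|_{H^1}\le C\nu_1^n\|g\|_{H^1}$ whenever $\mu(g)=0$.

Fix $\nu\in(\nu_1,1)$. For $\eta\in(0,1]$ introduce the equivalent Hilbert norm
\[
\|g\|_{(\eta)}^2=|\mu(g)|^2+\eta^2\sum_{n\ge0}\nu^{-2n}\|\cL^n(g-\mu(g))\|^2_{H^1}.
\]
The operator $\cL$ is a contraction from $\|\cdot\|_{(\eta)}$ to $\|\cdot\|_{(\min\{1,\eta/\nu\})}$. Multiplication by $b\in\fB$ has norm at most $C/\eta$ for $\|\cdot\|_{(\eta)}$.

Let $m\le N$ be the number of angles, and let $\cX=H^{\otimes m}\otimes\cH^{\otimes\iota}$ carry the Hilbert tensor norm. We take $\eta=1$ unless otherwise stated. Integration with respect to $\mu^{\otimes m}$ is the orthogonal projection $\sP$ on the constant functions, which we identify with $\cH^{\otimes\iota}$. Splitting each factor $H$ into constants and zero average functions, we get
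\[
\cL^{\otimes m}=\sP+\cQ,\qquad\sP\cQ=\cQ\sP=0,\qquad\|\cQ\|\le\nu .
\]
The operator $\sB$ acts entry by entry, through at most four functions of one angle. Hence $\|\sB\|_{(\eta)}\le C/\eta$ \emph{uniformly in $m$ and $N$}. Also $\sP\sB\sP=0$.

Put $s=\sqrt\ve$, $\sG=s^2\sA+s\sB$ and $\cT=\cL^{\otimes m}e^{\sG}$. Since $e^{\sG}$ is conjugation by $U_1(\theta)$, the definition of $\cL$ gives, for $\iota=1$,
\begin{equation}\label{eq:FK}
\sP\cT^nS=\int U_n(\theta)S(\theta)U_n(\theta)^\dagger\,\mu^{\otimes m}(d\theta).
\end{equation}
For $\iota=2$ the same holds with $U_n\otimes U_n$. Thus $R_n^{(\iota)}=\sP S_n$, where
\[
S_n=\cT^nS_0,\qquad S_0(\theta)=R_0^{(\iota)}\prod_\alpha\frac{\rho_\alpha}{\rho_\star}(\theta_\alpha).
\]

\subsubsection{An invariant graph}
Let $\sE=e^{\sG}-1$. We look for $h=(1-\sP)h\sP$ and $T$ such that
\begin{equation}\label{eq:graph}
\cT(\sP+h)=(\sP+h)T\quad\text{on }\cH^{\otimes\iota}.
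\end{equation}
Applying $\sP$ and $1-\sP$, we see that this is equivalent to
\begin{equation}\label{eq:fixed}
T=1+\sP\sE(\sP+h),\qquad h=(1-\cQ)^{-1}(\cQ-h)\sE(\sP+h).
\end{equation}
As $\|\sE\|\le C|s|$, the last expression is a contraction of the ball $\|h\|\le1$ for all small complex $s$. Its fixed point is holomorphic in $s$, and $\|h\|\le C|s|$.

With $\sN=(1-\cQ)^{-1}(\cQ-h)$ we have $h=(1-\sN\sE)^{-1}\sN\sE\sP$. Write $\sE=\sG+\sG\Theta\sG$, where $\Theta=\sum_{j\ge0}\sG^j/(j+2)!$. Then
\[
T-1=s^2\sA+\sP\sG\Lambda\sG\sP,\qquad
\Lambda=\Theta+(1+\Theta\sG)(1-\sN\sE)^{-1}\sN(1+\sG\Theta).
\]
By \eqref{eq:Pi}, $\sG\sP=s\,(s,\sB)\nabla\sP$ and $\sP\sG=s\nabla^*\binom{-s\sP}{\sP\sB}$. Hence $L=\sA+\nabla^*\sfc\nabla$ with
\begin{equation}\label{eq:c}
\sfc=\binom{-s\sP}{\sP\sB}\Lambda\,(s,\sB).
\end{equation}
This is a uniformly bounded holomorphic function of $s$ in a fixed disc. At $s=0$ we have $\Lambda=\frac12+\sum_{n\ge1}\cQ^n$, so $\sP\sB\Lambda\sB\sP=-\Gamma$ by the definition of $\gamma$. This proves (a).

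\subsubsection{Dissipation}
By \eqref{eq:Pi} and (a),
\[
(\sA\Pi-\Pi\sA)R=-\sA R+\cO(\|\Pi R\|),\qquad LR=\sA R+\cO(\|\Pi R\|+s\|\nabla R\|).
\]
Since $\Re\ip R{LR}\le-c\|\Pi R\|^2+Cs\|\nabla R\|^2$, we obtain
\[
\Re\ip R{M_+LR}\le-c\|\Pi R\|^2-\beta\|\sA R\|^2+C\beta\|\Pi R\|\,\|\nabla R\|+Cs\|\nabla R\|^2 .
\]
Choosing first $\beta$ and then $\ve_0$ small gives the first inequality in (b). The second follows, because the additional term $\ve^2\ip{LR}{M_+LR}$ is at most $C\ve^2\|\nabla R\|^2$. For the adjoint, replace $\sA$ by $-\sA$.

\subsubsection{The transient}
The norm of $S_0$ can be exponentially large in $N$, so we begin with a weaker norm. For $\eta=N^{-1/3}$,
\[
\|S_0\|_{(\eta)}\le2N(1+C\eta^2)^{N/2}\le e^{CN^{1/3}} .
\]
Each application of $\cT$ costs a factor $e^{C/\eta}$ and improves $\eta$ to $\min\{1,\eta/\nu\}$. The exponents form a geometric sum. So $\|S_{n_*}\|\le e^{CN^{1/3}}$ for some $n_*\le C\ln N$.

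Let $Y_n=(1-\sP-h)S_n$. Since $(1-\sP-h)(\sP+h)=0$, Equation \eqref{eq:graph} yields
\[
Y_{n+1}=(1-\sP-h)\cT Y_n,\qquad R^{(\iota)}_{n+1}=TR_n^{(\iota)}+\sP\cT Y_n .
\]
For small $\ve_0$ we have $\|(1-\sP-h)\cT\|\le\nu+Cs\le(1+\nu)/2$. Therefore $\sum_{n\ge n_0}\|Y_n\|\le Ce^{-c\sqrt N}$, and (c) follows from $\|T^n\|\le2$. \qed

\subsection{Structure of the effective generator}
Call a sequence of operators $\mathsf u$ on the spaces $\cH$ \emph{local} if, for some $\ell$,
\[
(\mathsf uR)(x,y)=\sum_{|i|,|j|\le\ell}u_{ij}\bigl((\sigma_{x+l})_{|l|\le\ell},(\sigma_{y+l})_{|l|\le\ell}\bigr)R(x+i,y+j).
\]
Here the $u_{ij}$ are bounded measurable functions, independent of $N$, whose values are linear maps of the $2\times2$ matrices. We use the same word for matrices of such operators. Products and adjoints of local operators are local, and so are $\sA,\Pi,\nabla$.

\begin{lemma}\label{lem:local}
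For $\iota=1$ we have $\sfa=\sum_{j\ge0}\ve^{j/2}\sfa_j$, where the $\sfa_j$ are local, commute with $R\mapsto R^\dagger$, and satisfy $\|\sfa_j\|\le C(4\ve_0)^{-j/2}$.
\end{lemma}
\begin{proof}
By \eqref{eq:div} it suffices to consider $\sfc$. The bound is Cauchy's estimate, after decreasing $\ve_0$. Since $\sE=\cO(s)$, Equation \eqref{eq:fixed} determines the Taylor coefficients of $h$ recursively. So each Taylor coefficient of \eqref{eq:c} is a finite combination, independent of $N$, of products of $\sA,\sB,\sP,\cQ,(1-\cQ)^{-1}$. All these commute with $\dagger$.

Only $\sA$ moves entries, and it moves them by at most one site. The last three operators preserve the functions of any given set of angles, and act on them in a way that does not depend on the other angles. Hence the matrix elements of each product depend only on the types near $x$ and $y$.
\end{proof}

Suppose now that there are finitely many types $a$, each of positive probability. Let $P_a$ be the projection on the $p$-coordinates at the sites of type $a$, and $P_0$ the projection on all the $r$-coordinates. Choose a basis $\phi_1,\dots,\phi_d$ of the real span of the functions $b_x(\theta_{\alpha_x})$. Then
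\begin{equation}\label{eq:V}
B(\theta)=\sum_{j=1}^d\phi_j(\theta)V_j,\qquad V_j=i\sum_ac_{aj}P_a .
\end{equation}
By \eqref{eq:B}, the vectors $\pm c_a\in\bR^d$ are all distinct. Put $X_0=\sA$ and $X_j=[V_j,\cdot\,]$, again extended by the Leibniz rule. Since $X_j=X_j\Pi$ for $j\ge1$, every $X_j$ factors through $\nabla$. For a word $v$ in the letters $0,\dots,d$, let $X_v$ be the corresponding product. Let $\varrho\ge1$ bound the norms of the $X_j$ on $(\cH,\|\cdot\|)$ and on $(\cH,\|\cdot\|_\infty)$.

\begin{lemma}\label{lem:finite}
Suppose that there are finitely many types, and decrease $\ve_0$ according to their number. There are real numbers $l_v$, the same for $\iota=1$ and $\iota=2$, such that
\[
L=\sum_{v\ne\emptyset}l_vX_v,\qquad\sum_v|l_v|(4\varrho)^{|v|}\le C .
\]
Moreover $\|T^nR\|_\infty\le2\|R\|_\infty$ for all $R\in\cH$ and $n\ge0$.
\end{lemma}
\begin{proof}
Consider the Banach algebra of formal series $\sum_vu_vX_v$ in noncommuting letters, whose coefficients are bounded operators on $H^{\otimes m}$, with norm $\sum_v\|u_v\|(4\varrho)^{|v|}$. In it, $\sG=s^2X_0+s\sum_j\phi_jX_j$ has norm $\cO(s)$. So \eqref{eq:fixed} can be solved there by contraction, with $h=\cO(s)$. Since $\sP\phi_j\sP=0$, the series $T-1$ has norm $\cO(s^2)$. Its coefficients are real scalars, and it has no constant term. Substituting the operators $X_j$ for the letters is a contractive homomorphism for both values of $\iota$. By uniqueness it gives back the previous $h$ and $T$.

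Since $m$ is bounded and $H^{\otimes m}$ embeds in $\cC^0(\bT^m)$, the series for $h$ shows that $\sup_\theta\|(hR)(\theta)\|_\infty\le Cs\|R\|_\infty\le\|R\|_\infty$. By \eqref{eq:graph}, $T^nR=\sP\cT^n(R+hR)$. The last claim now follows from \eqref{eq:FK}.
\end{proof}

\section{Hydrodynamic limit}\label{sec:hydro}

From here to the end of Section \ref{sec:final} the pattern is aperiodic and $\ve=\ve_N\to\ve_*$. We fix $k\in2\pi\bZ\setminus\{0\}$ and set $\psi(u)=e^{iku}$. For sequences in $\cH$ or $\cH^2$, we write $Q_N\simeq Q_N'$ if $\|Q_N-Q_N'\|\to0$. The goal of this section is the following.

\begin{theorem}\label{thm:hydro}
With $D=D(\ve_*)$ defined in \eqref{eq:D}, for almost every pattern,
\[
\lim_{N\to\infty}\sup_{n\ge0}\bigl\|T^{*n}\psi-e^{-Dk^2t_n}\psi\bigr\|=0 .
\]
\end{theorem}
\begin{proof}
Proposition \ref{prop:mode} below provides $\Psi_N\simeq\psi$ such that
\[
T^*\Psi_N=(1-\ve N^{-2}Dk^2)\Psi_N+\ve N^{-2}o(1).
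\]
Iterate this relation using $\|T^{*n}\|\le2$. Since $D>0$, the errors form a geometric series with sum $o(1)$, uniformly in $n$.
\end{proof}

\subsection{Stationary matrices}
A \emph{stationary matrix} is a kernel $Q(x,y)$, $x,y\in\bZ$, with $2\times2$ matrix values, which depends measurably on $\sigma$ and is covariant under shifts. Let $\cH_\infty$ be the separable Hilbert space of those with
\[
\|Q\|^2=\tfrac12\mathbf E\sum_y|Q(0,y)|^2=\tfrac12\mathbf E\sum_x|Q(x,0)|^2<\infty .
\]
Here $|\cdot|$ is the Frobenius norm, and $\mathbf E$ is the expectation for $\mathbf P$. Let $\cM\subset\cH_\infty$ consist of those which are essentially bounded as operators on $\ell^2(\bZ;\bC^2)$. Local operators act on $\cH_\infty$ by their defining formula. We write $Q^N\in\cH$ for the restriction of $Q$ to $\{1,\dots,N\}^2$.

\begin{lemma}\label{lem:birkhoff}
Let $Q,\tilde Q\in\cH_\infty$, $Y\in\cM$, and let $\mathsf u$ be local. Almost surely, for all $\vf,\tilde\vf\in\cC^0(\bT)$,
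\begin{gather*}
\ip{\vf Q^N}{\tilde\vf\tilde Q^N}\to\ip Q{\tilde Q}\int\bar\vf\tilde\vf,\\
\vf Q^N\simeq Q^N\vf,\qquad\mathsf u(\vf Q^N)\simeq\vf(\mathsf uQ)^N,\qquad(YQ)^N\simeq Y^NQ^N .
\end{gather*}
\end{lemma}
\begin{proof}
Birkhoff's theorem, applied to the row sums, gives $\limsup\|Q^N\|\le\|Q\|$. For the first three claims we may therefore assume that $Q,\tilde Q$ vanish for $|x-y|$ large. The boundedly many rows near $1$ and $N$ then contribute $o(1)$. On the other rows the claims follow from Birkhoff's theorem and uniform continuity. Finally,
\[
\|(YQ)^N-Y^NQ^N\|^2\le\|Y\|_\infty^2\Bigl(\frac1{2N}\sum_{y=1}^N\sum_{x\in\bZ}|Q(x,y)|^2-\|Q^N\|^2\Bigr)\to0 .\qedhere
\]
\end{proof}

It follows that norm bounds and adjoints of local operators pass to $\cH_\infty$. By Lemma \ref{lem:local}, the series for $\sfa$ at $\ve=\ve_*$ defines a bounded operator on $\cH_\infty^2$, still called $\sfa$, which is norm continuous in $\ve_*$. Lemma \ref{lem:birkhoff} extends to $\mathsf u=\sfa$ and $\mathsf u=\sfa^*$.

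\begin{remark}
We apply Lemma \ref{lem:birkhoff} only to countably many matrices, whose choice depends on $\mathbf P$ and $\ve_*$ alone. Whenever a test matrix ranges over a closed subspace, we take it in a countable dense subset and extend the resulting identity by continuity. We fix a pattern outside the union of the corresponding null sets.
\end{remark}

Aperiodicity enters through the next lemma, which says that energy is the only conserved quantity.

\begin{lemma}\label{lem:kernel}
If $Q\in\cH_\infty$ and $\nabla Q=0$, then $Q$ is a multiple of the identity.
\end{lemma}
\begin{proof}
The blocks $rp$ and $pr$ vanish. By \eqref{eq:wave}, $\delta Q(x+1,y-1)=\delta Q(x,y)$. So the summable sequence $\mathbf E|\delta Q(0,y)|^2$ has period two in $y$, and $\delta Q=0$. By ergodicity, $Q^{pp}(x,x+d)$ is a constant independent of $x$ and $\sigma$. For $d\ne0$ it vanishes on the event $\sigma_x\ne\sigma_{x+d}$, so it is zero. Thus $Q^{pp}=z\cdot1$ for some $z\in\bC$, and \eqref{eq:wave} gives $(Q^{rr}-z)\partial=0$. The rows of $Q^{rr}$ are in $\ell^2$ and $\partial^\dagger$ is injective on $\ell^2$. Hence $Q^{rr}=z\cdot1$.
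\end{proof}

\subsection{The diffusion coefficient}
Let $\cV$ be the closure of $\nabla\cH_\infty$ in $\cH_\infty^2$, so that $\cV^\perp=\ker\nabla^*$. Let $\bj=(\fj,0)$. For smooth $\vf$, \eqref{eq:current} and Lemma \ref{lem:birkhoff} give
\begin{equation}\label{eq:test}
N\nabla\bigl(z\vf+N^{-1}\vf'Q^N\bigr)\simeq\vf'(z\bj+\nabla Q)^N,\qquad z\in\bC .
\end{equation}
Inserting this in \eqref{eq:sector}, we find $\Re\ip G{\sfa G}\ge c\|G\|^2$ for all $G\in\bC\bj+\cV$. By the Lax--Milgram theorem there is a unique $F\in\bj+\cV$ with $\sfa F\perp\cV$. We define
\begin{equation}\label{eq:D}
D(\ve_*)=\ip\bj{\sfa F}=\ip F{\sfa F}.
\end{equation}
This is continuous in $\ve_*$. It is real, because $\dagger$ is antiunitary, commutes with $\sfa$ and $\nabla$, and fixes $\fj$.

To see that $D>0$, let $W=A\fj+\fj A$. Since $A^2=\Delta-\omega_0^2$, we have $W(x,x\pm1)=\pm1$, and all other entries vanish. So $W$ commutes with $A$ and $\|W\|^2=2$. For $\zeta=(-AW,0)$ it follows that
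\begin{equation}\label{eq:zeta}
\nabla^*\zeta=0,\qquad\ip\zeta\bj=\tfrac12\ip W{A\fj+\fj A}=1 .
\end{equation}
Hence $\ip\zeta F=1$ and $D\ge c\|F\|^2\ge c\|\zeta\|^{-2}$.

\subsection{Approximate eigenvectors}
The next statement plays the role of a fluctuation-dissipation relation.

\begin{proposition}\label{prop:mode}
There are $\Psi_N\in\cH$ such that
\[
\Psi_N\simeq\psi,\qquad N\nabla\Psi_N\simeq\psi'F^N,\qquad N^2L^*\Psi_N\simeq-Dk^2\Psi_N .
\]
\end{proposition}
\begin{proof}
The form $\mathfrak b(Q,R)=\ip QR+N^2\ip{\nabla Q}{\sfa\nabla R}$ is coercive by \eqref{eq:sector}. Define $\Psi_N$ by
\begin{equation}\label{eq:resolvent}
\mathfrak b(Q,\Psi_N)=(1+Dk^2)\ip Q\psi\qquad\text{for all }Q\in\cH .
\end{equation}
Then $\|\Psi_N\|+N\|\nabla\Psi_N\|\le C$. By Lemma \ref{lem:birkhoff}, a diagonal argument and the Riesz theorem, every subsequence has a further subsequence along which
\[
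\ip{\vf Q^N}{\Psi_N}\to\int\bar\vf\,\ip Qv,\qquad
\ip{\vf\Phi^N}{N\nabla\Psi_N}\to\int\bar\vf\,\ip\Phi G
\]
for all test objects $\vf,Q,\Phi$. Here $v\in L^2(\bT;\cH_\infty)$ and $G\in L^2(\bT;\cH_\infty^2)$. Taking $Q=\nabla^*\Phi$ shows that $\nabla v=0$. By Lemma \ref{lem:kernel}, $v$ is a scalar function.

\emph{Step 1: $v\in H^1(\bT)$ and $G-v'\bj\in\cV$ almost everywhere.} Let $\Phi=(\Phi_1,\Phi_2)\in\ker\nabla^*$. Take $\vf,\chi\in\cC_c^\infty((0,1))$ with $\chi=1$ near the support of $\vf$, and put $\Xi=\vf\Phi^N\chi\simeq\vf\Phi^N$. The equation $\nabla^*\Phi=0$ holds entry by entry, and $\Xi$ vanishes near the ends of the chain. Hence, exactly,
\[
\nabla^*\Xi=-[A,\vf]\Phi_1^N\chi-\vf\Phi_1^N[A,\chi].
\]
Since $\vf\chi'=0$, \eqref{eq:current} and Lemma \ref{lem:birkhoff} give $N\nabla^*\Xi\simeq-\vf'(\fj\Phi_1)^N$. Passing to the limit in $\ip\Xi{N\nabla\Psi_N}=\ip{N\nabla^*\Xi}{\Psi_N}$, we get
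\begin{equation}\label{eq:closed}
\int\bar\vf\,\ip\Phi G=-\ip\Phi\bj\int\bar\vf'\,v .
\end{equation}
For $\Phi=\zeta$ no cutoff is needed, because the periodic version of $AW$ commutes with $A$ on $\bZ_N$. In this case \eqref{eq:closed} holds for all $\vf\in\cC^\infty(\bT)$. By \eqref{eq:zeta}, $v\in H^1(\bT)$ with $v'=\ip\zeta G$. For general $\Phi$, \eqref{eq:closed} now says that $G-v'\bj\perp\ker\nabla^*$.

\emph{Step 2: identification.} Testing \eqref{eq:resolvent} with $N^{-1}\vf Q^N$ gives $\sfa G\perp\cV$ almost everywhere. By Step 1 and coercivity, $G=v'F$. Testing with $\vf\in\cC^\infty(\bT)$ then gives $v-Dv''=(1+Dk^2)\psi$. So $v=\psi$, and the whole sequence converges.

\emph{Step 3: strong convergence.} Given $\delta>0$, choose $F_\delta=\bj+\nabla Q$ with $\|F-F_\delta\|\le\delta$. Put $\tilde\Psi=\psi+N^{-1}\psi'Q^N$ and $Y=\Psi_N-\tilde\Psi$. By \eqref{eq:resolvent}, \eqref{eq:test} and Step 2,
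\[
\mathfrak b(Y,\Psi_N)\to0,\qquad\mathfrak b(Y,\tilde\Psi)\to k^2\ip{F-F_\delta}{\sfa F_\delta}=\cO(\delta).
\]
Coercivity yields $\limsup(\|Y\|^2+N^2\|\nabla Y\|^2)\le C\delta$, which proves the first two claims. Finally, by \eqref{eq:div} and \eqref{eq:resolvent},
\[
-N^2M_-L^*\Psi_N=(1+Dk^2)\psi-\Psi_N\simeq Dk^2\psi\simeq Dk^2M_-\psi .
\]
Since $\|M_-^{-1}\|\le2$, the third claim follows.
\end{proof}

\section{Law of large numbers}\label{sec:lln}

In this section there are finitely many types. We assume that, for some $n_1=n_1(N)\ge n_0$ and some $C_1$ independent of $N$,
\begin{equation}\label{eq:bounded}
\sup_{n\ge n_1}\|R_n\|_\infty\le C_1 .
\end{equation}

\begin{theorem}\label{thm:variance}
Under \eqref{eq:bounded},
\[
\lim_{N\to\infty}\sup_{n\ge n_1}\Bigl|\bE|Z_n(\psi)|^2-e^{-2Dk^2(t_n-t_{n_1})}\bE|Z_{n_1}(\psi)|^2\Bigr|=0 .
\]
\end{theorem}

A \emph{window} is a set $I$ of $\lceil N^2/\ve\rceil$ consecutive integers $n\ge n_1$, and $\av_I$ is the average over $n\in I$. The proof rests on the following analogue of the one-block estimate of \cite{GPV}, whose proof we postpone.

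\begin{proposition}\label{prop:loceq}
If $G\in\cH_\infty$ is orthogonal to the identity, then
\[
\lim_{N\to\infty}\sup_I\av_I\bE|Z_n(\psi G^N)|^2=0 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:variance}]
Write $\Psi=\Psi_N$ and $y_n=\ip{\Psi\otimes\Psi^\dagger}{T_2^{n-n_1}R^{(2)}_{n_1}}$. By Theorem \ref{thm:reduction}(c) and \eqref{eq:CS}, uniformly in $n\ge n_1$,
\[
y_n=\bE|Z_n(\psi)|^2+o(1),\qquad
\frac{N^2}\ve(y_{n+1}-y_n)=N^2\ip{L_2^*(\Psi\otimes\Psi^\dagger)}{R_n^{(2)}}+o(1).
\]
Expand $L_2^*$ by Lemma \ref{lem:finite} and apply the Leibniz rule. The terms in which all the letters fall on the same factor add up to $L^*\Psi\otimes\Psi^\dagger+\Psi\otimes(L^*\Psi)^\dagger$. By Proposition \ref{prop:mode} and \eqref{eq:CS}, they contribute $-2Dk^2y_n+o(1)$.

Each word $v$ produces fewer than $2^{|v|}$ other terms. They have the form
\begin{equation}\label{eq:mixed}
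\pm\,l_v\,\bE\bigl[Z_n(NX_{v'}\Psi)\,\overline{Z_n(NX_{v''}\Psi)}\bigr],
\end{equation}
with $v',v''$ nonempty and $|v'|+|v''|=|v|$. As $N\|\nabla\Psi\|\le C$, such a term is at most $C|l_v|\varrho^{|v|}$. So all the words longer than $\ell$ contribute at most $C2^{-\ell}$.

For a fixed nonempty $v'$, Proposition \ref{prop:mode} and Lemma \ref{lem:birkhoff} give $NX_{v'}\Psi\simeq\psi G^N$. Here $G$ is either in the range of some $X_j$, or equal to $ikF_1$ with $F_1\in\fj+\overline{\sA\cH_\infty}$. In both cases $G\perp1$, because $X_j^*1=0$ and $\fj\perp1$. By Proposition \ref{prop:loceq}, the modulus of \eqref{eq:mixed} tends to zero on average over any window. Since $\ell$ is arbitrary,
\[
y_{n+1}=(1-2Dk^2\ve N^{-2})\,y_n+\ve N^{-2}\,\mathrm{err}_n,\qquad\sup_I\av_I|\mathrm{err}_n|\to0 .
\]
We solve this recursion and group the errors into windows. Their total contribution is at most $C\sum_{j\ge0}e^{-2Dk^2j}\sup_I\av_I|\mathrm{err}_n|=o(1)$.
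\end{proof}

\subsection{Local equilibrium}
We now prove Proposition \ref{prop:loceq}. We use the following standard facts \cite[Chapter V]{Ta}. The algebra $\cM$ is a von Neumann algebra: it consists of the $2\times2$ matrices over the group measure space algebra of the shift. The functional $\ip1\cdot$ is a faithful normal tracial state on it, and $\cH_\infty$ is the associated $L^2$ space. In an infinite dimensional factor with such a trace, every projection has subprojections of all smaller traces, and projections of equal trace are equivalent.

\subsubsection{The limiting covariance}
Take any sequence of windows $I_N$. By \eqref{eq:CS} and \eqref{eq:bounded}, every subsequence has a further subsequence along which
\[
\av_{I_N}\bE\bigl[Z_n(\psi G^N)\overline{Z_n(\psi\tilde G^N)}\bigr]\to\ip G{K\tilde G}
\]
for all test matrices, where $K$ is an operator on $\cH_\infty$ with $0\le K\le C_1$. We must show that $K$ vanishes on $1^\perp$.

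By \eqref{eq:R2}, $\|R_{n_1}^{(2)}\|^2\le CN$. So \eqref{eq:energy} and Theorem \ref{thm:reduction}(c) give
\[
\av_{I_N}\|X_jR_n^{(2)}\|^2\le C\av_{I_N}\|\nabla R_n^{(2)}\|^2\le C/N .
\]
Pairing $X_jR_n^{(2)}$ with $\psi G^N\otimes(\psi\tilde G^N)^\dagger$, we obtain
\[
\ip{X_jG}{K\tilde G}+\ip G{KX_j\tilde G}=0 .
\]
That is, $K$ commutes with every $X_j$. Writing $\ad Y=[Y,\cdot\,]$, the set
\[
\fg=\{Y\in\cM:\ \ad Y\text{ commutes with }K\}
\]
is therefore a weakly closed complex Lie algebra containing $A$ and the $V_j$.

\subsubsection{The Lie algebra is large}
Let $\cN\subset\cM$ be the von Neumann algebra generated by $A$ and the $P_a$. An element of its center is annihilated by $\nabla$, so $\cN$ is a factor by Lemma \ref{lem:kernel}. It is infinite dimensional, since $A$ has infinite spectrum.

Consider the star graph with center $0$ and one leaf for each type. By aperiodicity it has at least three vertices. We claim that
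\begin{equation}\label{eq:corner}
P_i\,\cN P_{i'}\subset\fg\qquad\text{for all vertices }i\ne i' .
\end{equation}
Put $E_a=P_aAP_0$, so that $A=\sum_a(E_a-E_a^\dagger)$. By \eqref{eq:V}, $E_a$ and $E_a^\dagger$ are joint eigenvectors of the $\ad V_j$, with the distinct eigenvalues $\pm\sqrt{-1}\,c_a$. Applying to $A$ suitable polynomials in the $\ad V_j$, we get $E_a,E_a^\dagger\in\fg$.

A nonzero product of these operators corresponds to a walk on the graph. We show by induction on the length that it lies in $\fg$ if the endpoints are distinct. Suppose first that the walk visits a third vertex. Cutting there, the product is $Y_2Y_1$, where both pieces are shorter and have distinct endpoints. Moreover $Y_1Y_2=0$, so $Y_2Y_1=[Y_2,Y_1]\in\fg$. Otherwise the product is $(EE^\dagger)^nE$, with $E$ equal to some $E_a$ or $E_a^\dagger$. As $E^2=0$, we have
\[
\bigl[[E,E^\dagger],(EE^\dagger)^{n-1}E\bigr]=2(EE^\dagger)^nE ,
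\]
which completes the induction.

The products span a self-adjoint algebra. Its weak closure contains the support projections of $E_aE_a^\dagger=-P_aA^2P_a$ and of $\sum_aE_a^\dagger E_a=-P_0A^2P_0$. These are $P_a$ and $P_0$, because $A$ is injective on $\ell^2$. So the closure is $\cN$, and \eqref{eq:corner} follows.

\subsubsection{Vanishing of the fluctuations}
Let $G\in P_i\cH_\infty P_{i'}$ with $i\ne i'$, let $i''$ be a third vertex, and fix $\ell\ge1$. Split $P_i$ into finitely many projections $\pi\in\cN$ of trace at most $\ip1{P_{i''}}/\ell$. For each $\pi$ there are partial isometries $Y_1,\dots,Y_\ell\in P_{i''}\cN P_i$ with
\[
Y_j^\dagger Y_j=\pi,\qquad\sum_jY_jY_j^\dagger\le1 .
\]
Since the three vertices are distinct, $[Y_j,G]=Y_jG$ and $[Y_j^\dagger,Y_jG]=\pi G$. Using $Y_j\in\fg$ and $(\ad Y_j)^*=\ad Y_j^\dagger$, we find
\begin{equation}\label{eq:equal}
\ip{Y_jG}{KY_jG}=\ip{\pi G}{KG},\qquad j=1,\dots,\ell .
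\end{equation}
On the other hand $(Y_jG)^N\simeq Y_j^N(\pi G)^N$ and $\sum_jY_j^N(Y_j^N)^\dagger\le1$. For every configuration,
\[
\sum_j\bigl|Z_n\bigl(\psi Y_j^N(\pi G)^N\bigr)\bigr|^2
\le\frac{|(\pi G)^Nw_n|^2}{(2N)^2}\sum_j\bigl|(Y_j^N)^\dagger\bar\psi w_n\bigr|^2
\le\frac{|(\pi G)^Nw_n|^2}{2N}.
\]
Take expectations and use \eqref{eq:CS} and \eqref{eq:equal}. This gives $\ell\ip{\pi G}{KG}\le C_1\|\pi G\|^2$. Summing over $\pi$ yields $\ell\ip G{KG}\le C_1\|G\|^2$. As $\ell$ is arbitrary and $K\ge0$, we conclude that $KG=0$.

The spaces $P_i\cH_\infty P_{i'}$, $i\ne i'$, span the range of $\Pi$, so $K\Pi=0$. By \eqref{eq:Pi}, $K\sA=\sA K\Pi+K\Pi\sA(1-\Pi)=0$. Thus $K$ vanishes on the range of $\nabla^*$, which is dense in $1^\perp$ by Lemma \ref{lem:kernel}. This proves Proposition \ref{prop:loceq}. \qed

\section{Proof of Main Theorem \ref{thm:main}}\label{sec:final}

\subsection{The initial layer}
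Under (I), we first show that an arbitrary configuration spreads out in a short macroscopic time, during which its profile hardly changes.

\begin{proposition}\label{prop:layer}
Assume \textup{(I)}. Let $\delta\in(0,\frac14)$ and $n_1=n_0+2\lceil\delta N^2/\ve\rceil$. Then
\[
\|R_{n_1}\|\le C_\delta,\qquad\sup_{n\le n_1}\bE|Z_n(\psi)-Z_0(\psi)|^2\le C(\delta^{\frac16}+N^{-\frac12}).
\]
If there are finitely many types, \eqref{eq:bounded} also holds, with $C_1$ depending on $\delta$.
\end{proposition}
\begin{proof}
\emph{Decay.} Let $Q_n=T^nQ$ or $Q_n=T^{*n}Q$, and suppose that $\|Q_n\|_1\le2$ for all $n$. We claim that
\begin{equation}\label{eq:decay}
\|Q_n\|^2\le C\bigl(1+t_n^{-2/3}\bigr).
\end{equation}
The sequence $y_n=\ip{Q_n}{M_\pm Q_n}$ is nonincreasing and comparable with $\|Q_n\|^2\le8N$. Let $C'\ge8$ be large. As long as $\|Q_n\|^2\ge C'$, Lemma \ref{lem:nash} with $\lambda=C'/\|Q_n\|^2$ gives $y_n^{5/2}\le CN^2\|\nabla Q_n\|^2$. By Theorem \ref{thm:reduction}(b), $y_{n+1}\le y_n-c\ve N^{-2}y_n^{5/2}$. Hence $y_{n+1}^{-3/2}\ge y_n^{-3/2}+c\ve N^{-2}$, and \eqref{eq:decay} follows.

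By Theorem \ref{thm:reduction}(c), this applies to $Q_n=T^nR_{n_0}$ and bounds $\|R_{n_1}\|$. With finitely many types, Lemma \ref{lem:finite} and duality give $\|T^{*n}Q\|_1\le2\|Q\|_1$. So \eqref{eq:decay} yields $\|T^{*n}Q\|\le C_\delta\|Q\|_1$ for $t_n\ge\delta$. By duality again, $\|T^nR\|_\infty\le C_\delta\|R\|$ for $t_n\ge\delta$. Combining this with the bound on $\|T^nR_{n_0}\|$ proves \eqref{eq:bounded}.

\emph{Displacement of the mean.} Let $Q_n=T^nR_{n_0}$. By \eqref{eq:sector},
\[
|\ip\psi{Q_{n+1}-Q_n}|\le C\ve N^{-1}\|\nabla Q_n\| .
\]
For $n=0$ this is $\cO(N^{-1/2})$. Consider a block $2^j\le n<2^{j+1}$ with $t=t_{2^j}\le1$. By Cauchy--Schwarz, \eqref{eq:energy} and \eqref{eq:decay}, it contributes at most $Ct^{1/2}\|Q_{2^j}\|\le Ct^{1/6}$. We sum over the blocks and use \eqref{eq:speed} for the first $n_0$ steps. This gives
\begin{equation}\label{eq:mean-layer}
|\bE(Z_n(\psi)-Z_0(\psi))|\le\delta':=C(\delta^{1/6}+N^{-1/2}),\qquad n\le n_1 .
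\end{equation}

\emph{Displacement in mean square.} The bound \eqref{eq:mean-layer} is uniform in the law of $(q,p)$. As $\omega_0>0$, it applies to every deterministic $w_0$ with $|w_0|^2=2N$. So the matrix $Y=\psi-\bE[U_n^\dagger\psi U_n]$ has numerical radius at most $\delta'$, and $\|Y\|_\infty\le2\delta'$. The matrix $\psi$ is unitary and $w_0$ is independent of the angles. Therefore
\[
\bE|Z_n(\psi)-Z_0(\psi)|^2\le\frac1{2N}\bE\bigl|(U_n^\dagger\psi U_n-\psi)w_0\bigr|^2
=\frac1N\Re\bE\bigl[(\psi w_0)^\dagger Yw_0\bigr]\le4\delta' .\qedhere
\]
\end{proof}

\subsection{Conclusion}
Both $\xi_N(t)$ and $\cE(t)$ are probability measures, so it is enough to take $\vf=\bar\psi$. Then $\cE(t,\bar\psi)=e^{-Dk^2t}\cE(0,\bar\psi)$. By \eqref{eq:speed} we may replace $\xi_N(t,\bar\psi)$ with $Z_n(\psi)$, where $t\in[t_n,t_{n+1}]$.

Under (I), take $n_1$ as in Proposition \ref{prop:layer}. Under (T), take $n_1=n_0$. In the latter case all the conclusions of that proposition hold trivially, by \eqref{eq:speed} and $\sup_n\|R_n\|_\infty\le C$.

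By Theorems \ref{thm:reduction}(c) and \ref{thm:hydro}, uniformly in $n\ge n_1$,
\[
\bE Z_n(\psi)=\ip{T^{*(n-n_1)}\psi}{R_{n_1}}+o(1)=e^{-Dk^2(t_n-t_{n_1})}\bE Z_{n_1}(\psi)+o(1).
\]
The steps $n\le n_1$ are controlled by Proposition \ref{prop:layer}. Letting $N\to\infty$ and then $\delta\to0$ proves (i).

If there are finitely many types, the last display and Theorem \ref{thm:variance} give
\[
\sup_{n\ge n_1}\Var Z_n(\psi)\le\Var Z_{n_1}(\psi)+o(1).
\]
Consequently $\sup_n\Var Z_n(\psi)\le2\Var Z_0(\psi)+C\delta^{1/6}+o(1)$. Under the hypothesis of (ii), $\Var Z_0(\psi)\to0$. Together with (i), this proves (ii). Formula \eqref{eq:D0} is established in Appendix \ref{app:D}. \qed

\appendix

\section{A Nash inequality}

\begin{lemma}\label{lem:nash}
Assume \textup{(I)}. Almost surely, for all large $N$, all $R\in\cH$ and all $\lambda\in[1/N,1]$,
\[
\|R\|^2\le C\lambda^{3/2}N^2\|\nabla R\|^2+C\lambda^{-1}\|R\|_1^2 .
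\]
\end{lemma}
\begin{proof}
The blocks $rp$ and $pr$ are part of $\Pi R$. Since $\partial^{-1}$ is bounded, \eqref{eq:wave} bounds $R^{rr}$ in terms of $R^{pp}$ and $\nabla R$. So it suffices to estimate $Y=R^{pp}$. Put
\[
d(x,y)=|[\Delta,Y](x,y)|+|Y(x,y)|\,1_{\{\sigma_x\ne\sigma_y\}},\qquad\cD=\sum_{x,y}d(x,y)^2 .
\]
By \eqref{eq:wave}, $\cD\le CN\|\nabla R\|^2$.

\emph{The pattern.} All indices are taken in $\bZ_N$. Let $\tau(x,y)$ be the least $j\ge1$ such that
\[
\sigma_{x+j}\ne\sigma_{y-j}\quad\text{and}\quad\sigma_{x+j+1}\ne\sigma_{y-j+1}.
\]
For $x\ne y$, let $\tau'(x,y)$ be the least $j\ge1$ with $\sigma_{x+j}\ne\sigma_{y+j}$.

Let $\ell<N/4$. For all but at most three values of $j\le\ell$, the four sites in the last display are distinct. Each site occurs in at most four of these quadruples. So we can select $(\ell-3)/16$ disjoint quadruples of distinct sites. By irregularity, each satisfies the display with probability at least $c_0^2$, conditionally on all the other sites. Hence $\mathbf P(\tau>\ell)\le Ce^{-c\ell}$, and the same argument applies to $\tau'$.

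By Borel--Cantelli, for large $N$ all the $\tau,\tau'$ are at most $\ell=C\ln N$. Outside $\cO(\ell)$ sites near the ends of the chain, $\tau_x=\tau(x,x)$ then agrees with a stationary sequence of finite second moment. By Birkhoff's theorem, $\sum_x\tau_x^2\le CN$.

\emph{Off-diagonal entries.} With $\tau=\tau(x,y)$, the last identity of \eqref{eq:wave} gives
\begin{equation}\label{eq:path}
\begin{split}
|\delta R(x,y)|\le{}&\sum_{j=0}^{\tau-1}d(x+j+1,y-j)\\
&+d(x+\tau,y-\tau)+d(x+\tau+1,y-\tau+1).
\end{split}
\end{equation}
Thus $\sum|\delta R|^2\le C\ell^2\cD$. For $x\ne y$,
\[
|Y(x,y)|\le\sum_{j=0}^{\tau'-1}|\delta R(x+j,y+j)|+d(x+\tau',y+\tau').
\]
Hence $\sum_{x\ne y}|Y(x,y)|^2\le C\ell^4\cD\le C\lambda^{3/2}N^2\cD$, because $\lambda^{3/2}N^2\ge\sqrt N$.

\emph{Diagonal entries.} Let $\cD_x$ be the sum of $d(x',y')^2$ over $x'+y'\in\{2x,2x+1,2x+2\}$. Then $\sum_x\cD_x\le C\cD$, and \eqref{eq:path} gives $|\delta R(x,x)|^2\le C\tau_x\cD_x$. Split $\bZ_N$ into arcs $I$ with $\lambda N\le|I|\le4\lambda N$. The squared oscillation of $Y(x,x)$ on $I$ is at most
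\[
C\sum_{x\in I}\tau_x\sum_{x\in I}\cD_x\le C(|I|N)^{1/2}\sum_{x\in I}\cD_x .
\]
Comparing $Y(x,x)$ with its mean on $I$, and summing over the arcs, we obtain
\[
\sum_x|Y(x,x)|^2\le C\lambda^{3/2}N^2\cD+\frac2{\lambda N}\Bigl(\sum_x|Y(x,x)|\Bigr)^2 .
\]
Since $\sum_x|Y(x,x)|\le2N\|R\|_1$, division by $2N$ concludes the proof.
\end{proof}

\section{The diffusion coefficient for a fast field}\label{app:D}

Let $\ve_*=0$ and $\gamma(b)=\gamma$ for all $b\in\fB$. Then $\Gamma=\gamma$ on the blocks $rp$ and $pr$, and $\sfd=\left(\begin{smallmatrix}0&-1\\1&\Gamma-\sA\end{smallmatrix}\right)$.

Represent translation invariant matrices by their $2\times2$ Fourier symbols. For almost every frequency, the symbols of $A$ and $[A,P_0]$ form an orthogonal basis of the off-diagonal $2\times2$ matrices. The component of $\fj$ along $A$ is $\fj_\parallel=\frac12A^{-1}W$.

For a scalar convolution $\chi$ we have $\nabla(\chi P_0)=(\chi[A,P_0],0)$. Therefore $(\fj-\fj_\parallel,0)\in\cV$. Also $\nabla\fj_\parallel=(0,\fj_\parallel)$. Hence
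\[
F_0=(\fj_\parallel,-\gamma^{-1}\fj_\parallel)\in\bj+\cV,\qquad\sfd F_0=(\gamma^{-1}\fj_\parallel,0)\in\ker\nabla^* .
\]
By \eqref{eq:div}, $\sfa F_0=\sfd F_0\perp\cV$, so $F=F_0$. It follows that
\[
D(0)=\frac{\|\fj_\parallel\|^2}\gamma=\frac1\gamma\int_0^1\frac{\sin^2(2\pi y)}{\kappa^2+\kappa^{-2}-2\cos(2\pi y)}\,dy=\frac1{2\gamma\kappa^2}.
\]

\section{Counterexamples}\label{app:sharp}

\begin{proof}[Proof of Theorem \ref{thm:sharp}\textup{(a)}]
As in \cite{HKS}, the obstruction is the conservation of quasi-momentum. Let $d$ be a period of the pattern, and let $N>8d^2$ be a multiple of $d$. Put $\psi(u)=e^{2\pi iu}$. Let $\mathfrak h$ be the $2d$-dimensional space of $d$-periodic vectors. The spaces $\psi^l\mathfrak h$ are invariant under the dynamics, and orthogonal for values of $l$ distinct modulo $N/d$.

Let $v\in\mathfrak h$ be the vector with $r=0$ and $p=1$, and let $j$ be uniformly distributed in $\bZ_N$. For each pair $1\le l<l'\le4d$, consider the initial condition
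\[
q=0,\qquad w_0=(\psi^{j+l}+\psi^{j+l'})\,v,
\]
with the same admissible law for the angles in all cases. Its energy density is the nonrandom function $1+\cos(2\pi(l'-l)x/N)$. The matrix $R_0$ is diagonal and bounded by $4$, so these data are thermal.

Write $U_n\psi^{j+l}v=\sqrt N\,\psi^{j+l}v_l$, where the $v_l$ are unit vectors of $\mathfrak h$. For the pair $(l,l')$, orthogonality gives $Z_n(\psi^{l'-l})=\frac12v_l^\dagger v_{l'}$. The Gram matrix of $v_1,\dots,v_{4d}$ has trace $4d$ and rank at most $2d$. So the sum of the squared moduli of its entries is at least $8d$; this is Welch's bound \cite{We}. Consequently, at all times,
\[
\sum_{l<l'}\bE|Z_n(\psi^{l'-l})|^2\ge\frac d2,
\]
where each term refers to its own initial condition. If (ii) held for all these data, then for $t_n\to t$ the sum would converge to $\frac14\sum_{l<l'}e^{-8\pi^2D(l'-l)^2t}$. For large $t$ this is less than $d/2$.
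\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}\textup{(b)}]
Let $\mathbf P$ be the stationary alternating renewal process on two types, in which a run has length at least $\ell$ with probability $\ell^{-4/3}$. The mean length is finite, and $\mathbf P$ is ergodic and aperiodic. By the law of large numbers and Borel--Cantelli, for all large $N$ the set $\{1,\dots,N\}$ contains an interval of length $\ell=\lfloor N^{2/3}\rfloor$ on which the type is constant.

Take a unit vector $\chi$ supported in this interval with $|\Delta\chi|\le C\ell^{-2}$. Let $Q$ be the orthogonal projection on the span of $(0,\chi)$ and $(\partial\chi,0)$. It commutes with $B(\theta)$, so $\Pi Q=0$. Moreover
\[
A(0,\chi)=(\partial\chi,0),\qquad A(\partial\chi,0)=(0,\Delta\chi-\omega_0^2\chi),\qquad|\partial\chi|\ge\omega_0 .
\]
Hence $\|[A,Q]\|_\infty\le C\ell^{-2}$. As $[A,Q]$ has rank at most four, $\|\nabla Q\|\le C\ell^{-2}N^{-1/2}$.

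Start from $w_0=\sqrt{2N}\,(0,\chi)$, so that $\ip Q{R_0}=1$. During the first $n_0$ steps, $\ip Q{R_n}$ changes by at most $Cn_0\ell^{-2}$. After that we use Theorem \ref{thm:reduction}(c), \eqref{eq:sector}, \eqref{eq:energy} and $\|R_{n_0}\|\le\sqrt{2N}$. We obtain
\[
|\ip Q{R_n}-1|\le C\ell^{-2}\bigl(\sqrt N+N\sqrt{t_n}\bigr)+Ce^{-c\sqrt N},
\]
which tends to zero for bounded $t_n$. So all but a vanishing fraction of the expected energy stays within $\cO(\ell)=o(N)$ sites. It remains to choose a subsequence along which the rescaled position of the interval converges.
\end{proof}

\end{document}
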